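\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\f{\mathbf{f}}
\def\g{\mathbf{g}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}[1][Proof]{\par\noindent{\em #1.} }{\hfill$\Box$\par\medskip}
\begin{document}
\title{The B. and M. Shapiro conjecture for entire functions
and a Laguerre--P\'olya theorem for Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rational function with only real critical points is real up to a
fractional linear transformation. We extend this theorem to meromorphic
functions, and to holomorphic curves in every dimension, of arbitrary finite
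order and beyond. The extra hypothesis is a sharp bound on the asymmetry of the
curve with respect to the real line. For curves of finite order we show that it
characterizes the limits of rational curves with only real inflection points.
\end{abstract}

Let $\f=(f_1,\ldots,f_p)$, $p\geq2$, be a vector of linearly independent entire
functions, and let $W=W(\f)$ be its Wronskian. A function is {\em real} if it is
real on the real line. We say that $\f$ is {\em equivalent to a real vector} if
the span of the $f_j$ has a basis of real functions. B. and M. Shapiro
conjectured that this is so whenever the $f_j$ are polynomials and $W$ has only
real zeros.

For $p=2$ the conjecture concerns the critical points of the rational function
$f_1/f_2$, and Eremenko and Gabrielov gave two proofs of it \cite{Ann,EG}.
Mukhin, Tarasov and Varchenko proved it for all $p$ by the Bethe ansatz
\cite{MTV}. Later proofs and refinements are due to Levinson and Purbhoo
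\cite{LP} and to Karp and Purbhoo \cite{KP}. The version for curves of positive
genus is studied in \cite{ESS,Sh}. The closest result on transcendental
functions known to us is \cite{MTV2}, where the $f_j$ are polynomials multiplied
by $e^{\lambda_jz}$ with real $\lambda_j$. Real meromorphic functions with real
critical points are discussed in \cite{Er}, and entire curves whose Wronskians
have few zeros in \cite{EZ}.

For general entire functions the statement is false, as
$(e^{\lambda z},e^{-\lambda z})$ with $\lambda^2\notin\R$ shows. So a bound on
the size of $\f$ cannot by itself take us to functions of exponential type, let
alone of higher order. Instead we compare $\f$ at conjugate points. Our standing
assumption is
\begin{equation}\label{stand}
W\ \mbox{is real and has only real zeros.}
\end{equation}
Here the reality of $W$ is a normalization. It is achieved by multiplying $\f$
by a zero-free function, which does not change the curve $(f_1:\ldots:f_p)$.

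For $0\leq k\leq p$ let $W_k(z)$ be the value of the entire function
$$\det\bigl(f_j(z_i)\bigr)\Big/\det\bigl(z_i^{j-1}/(j-1)!\bigr)$$
at $z_1=\ldots=z_k=z$, $z_{k+1}=\ldots=z_p=\bar z$. Thus $W_p(z)=W(z)$,
$W_0(z)=W(\bar z)$, and $W_k=W$ on the real line. We call the $W_k$ the
{\em split Wronskians}, and define the {\em asymmetry} of $\f$ by
$$A(z)=\max_{0\leq k\leq p}|W_k(z)/W(z)|\geq1.$$
We use the usual notation
$$m(r,h)=\frac1{2\pi}\int_0^{2\pi}\log^+|h(re^{i\theta})|\,d\theta,\qquad
T(r)=\frac1{2\pi}\int_0^{2\pi}\log\|\f(re^{i\theta})\|\,d\theta.$$

\begin{theorem}\label{main}
Suppose that $\f$ satisfies $(\ref{stand})$, that
\begin{equation}\label{asym}
\liminf_{r\to\infty}\frac{m(r,A)}r=0,
\end{equation}
and that
\begin{equation}\label{growth}
\liminf_{r\to\infty}\frac{\log T(r)}r=0.
\end{equation}
Then $\f$ is equivalent to a real vector.
\end{theorem}

Condition (\ref{growth}) holds for all $\f$ of finite order, and for many of
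infinite order. For polynomials $m(r,A)=O(\log r)$, so Theorem~\ref{main}
contains the Shapiro conjecture. Our proof does not use that result. Both
hypotheses are sharp: the theorem fails if the zero in (\ref{asym}) is replaced
by any positive number, and it fails if (\ref{growth}) is replaced by
$\log T(r)=O(r)$.

The classical theorem of Laguerre and P\'olya describes the limits of
polynomials with real zeros \cite[Ch.~VIII]{Levin}. Our second result does the
same for curves and their inflection points. Call $\f$ {\em approximable} if
$\P_n/h_n\to\f$ locally uniformly, where the $\P_n$ are polynomial vectors whose
Wronskians have only real zeros, and $h_n$ is holomorphic and zero-free in
$|z|<n$.

\begin{theorem}\label{LPthm}
Let the $f_j$ be of finite order, and let $W$ be real. The following are
equivalent:

{\rm(a)} $\f$ is approximable;

{\rm(b)} $W$ has only real zeros, and $(\ref{asym})$ holds;

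{\rm(c)} $W$ has only real zeros, and $|W_k|\leq|W|$ in $\C$ for all $k$.
\end{theorem}

Theorem~\ref{LPthm} is false for some $\f$ with $\log T(r)=O(r)$. We do not know
whether it holds for all $\f$ of infinite order that satisfy (\ref{growth}).

For $p=2$ and $g=f_1/f_2$ we have $A^2=\max\{1,|Q|\}$, where
$$Q(z)=\frac{(g(z)-g(\bar z))^2}{(z-\bar z)^2g'(z)g'(\bar z)}.$$
Every meromorphic function of finite order with real critical points (multiple
poles included) is such a ratio, with $f_1,f_2$ of finite order, without common
zeros, and satisfying (\ref{stand}). So the theorem of \cite{Ann,EG} extends as
follows.

\begin{corollary}
Let $g$ be a meromorphic function of finite order with only real critical
points. If $m(r,Q)=o(r)$, then $\phi\circ g$ is real for some fractional linear
$\phi$. This hypothesis holds if and only if $|Q|\leq1$, and if and only if $g$
is a locally uniform limit of rational functions with only real critical points.
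\end{corollary}

Theorem~\ref{main} is deduced from a criterion which needs no restriction on the
growth of $\f$. Let $F$ be the Wronski matrix, with rows
$\f,\f',\ldots,\f^{(p-1)}$, and put
$$K(z)=F(z)F(\bar z)^{-1},\qquad D(z)=\det\bigl(I+K(z)\overline{K(z)}\bigr).$$
The bar means conjugation of the entries, without transposition. Thus $D$ is
Study's determinant of the quaternionic matrix $I+Kj$.

\begin{theorem}\label{crit}
A vector $\f$ satisfying $(\ref{stand})$ is equivalent to a real vector if and
only if $\liminf_{r\to\infty}m(r,D)/r=0$.
\end{theorem}

The three theorems are proved in Section 1. The proof of Theorem~\ref{crit}
rests on the fact that $\log|D|$ is subharmonic. In Section 2 we give explicit
classes of functions that satisfy (\ref{asym}), and the examples showing
sharpness. The standard facts of Nevanlinna theory that we use are in
\cite{Hayman}.

\section{Proof of the main theorems}

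We write $z=x+iy$, $\partial=\partial/\partial z$,
$\bar\partial=\partial/\partial\bar z$ and $h^*(z)=\overline{h(\bar z)}$. The zero
set of $W$ is denoted by $Z$, and $e_1,\ldots,e_p$ are the coordinate columns.

\subsection{The matrix $K$}

We need the following form of the Phragm\'en--Lindel\"of principle.

\begin{lemma}\label{PL}
Let $u$ be subharmonic in $\C\setminus\R$. Suppose that $\limsup u\leq0$ at every
real point outside $Z$, and $u^+(z)=O(\log(1/|z-a|))$ as $z\to a\in Z$. If
$\liminf_{r\to\infty}r^{-1}\int_0^{2\pi}u^+(re^{i\theta})\,d\theta=0$, then
$u\leq0$.
\end{lemma}

\begin{proof}
In the upper half-disc of radius $r$, the function $u$ is at most the Poisson
integral of $u^+$ over the semicircle. The points $a\in Z$ do not matter, since
we may subtract $\epsilon\Re((z-a)/i)^{-1/2}$ for each of them and let
$\epsilon\to0$. At a fixed point this integral is $O(r^{-1}\int u^+d\theta)$.
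The lower half-plane is treated in the same way.
\end{proof}

Outside $Z$ we have $F'=HF$, where $H$ is a companion matrix: its first $p-1$
rows are $e_2^T,\ldots,e_p^T$. By induction, the $i$-th derivative of $F^{-1}e_p$
equals $F^{-1}(\pm e_{p-i}+\ldots)$, where the dots stand for a combination of
$e_{p-i+1},\ldots,e_p$. Hence
\begin{equation}\label{span}
F^{-1}e_p\ \mbox{and its first $p-1$ derivatives are linearly independent.}
\end{equation}

\begin{proposition}\label{subD}
Under $(\ref{stand})$, the function $\log|D|$ is subharmonic in $\C\setminus Z$.
If it is constant near a point $x_0\in\R\setminus Z$, then $\f$ is equivalent to
a real vector.
\end{proposition}

\begin{proof}
The matrix $M=(F^*)^{-1}F$ is holomorphic in $\C\setminus Z$, and $M^*=M^{-1}$.
Since $K\overline K=F\,\overline M\,(F^*)^{-1}$ is similar to $M\overline M$, we
have $D=\det(I+M\overline M)$. Only the last row of $H-H^*$ can be non-zero, so
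$$M'=(F^*)^{-1}(H-H^*)F=\xi\eta^T,\qquad\xi=(F^*)^{-1}e_p,$$
with a holomorphic column $\eta$. Where $D\neq0$, put $B=(I+M\overline M)^{-1}$.
Then $\partial\log D=\tr(M'\,\overline MB)$, and
$$\bar\partial(\overline MB)=(I-\overline MBM)\,\overline{M'}\,B
=\overline B\,\overline{M'}\,B.$$
Therefore
\begin{equation}\label{key}
\partial\bar\partial\log D=\tr\bigl(\xi\eta^T\,\overline B\,\bar\xi\bar\eta^T B\bigr)
=\bigl|\eta^T\overline B\,\bar\xi\,\bigr|^2\geq0.
\end{equation}
At the zeros of $D$ we have $\log|D|=-\infty$, so $\log|D|$ is subharmonic.

Suppose that it is constant near $x_0$, where $D=2^p$. The function
$$\eta(z)^T\bigl(I+M^*(w)M(z)\bigr)^{-1}\xi^*(w)
=\eta(z)^T\bigl(M(z)+M(w)\bigr)^{-1}\xi(w)$$
is holomorphic near $(x_0,x_0)$; the two sides agree because $M^*=M^{-1}$ and
$M\xi^*=\xi$. By (\ref{key}) it vanishes for $w=\bar z$, hence identically. Fix
$z$ and put $\ell(w)=\eta(z)^T(M(z)+M(w))^{-1}$. Then $\ell\xi=0$, and
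$$\ell'(w)=-\ell(w)\xi(w)\,\eta(w)^T\bigl(M(z)+M(w)\bigr)^{-1}=0.$$
So $\ell$ is a constant row which annihilates all $\xi(w)$. By (\ref{span}),
applied to $\f^*$, we get $\ell=0$. Thus $\eta=0$, the matrix $M$ is constant,
and $\f=\f^*M$. The span of the $f_j$ is then invariant under $h\mapsto h^*$, so
it has a real basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
The matrix $K$ does not depend on the choice of the basis. If $\f$ is real, then
$K\overline K=I$ and $D=2^p$. Conversely, suppose that $\liminf m(r,D)/r=0$, and
put $u=\log|2^{-p}D|$. On $\R\setminus Z$ we have $K=I$ and $u=0$. As the entries
of $W(\bar z)K(z)$ are continuous, $u^+$ has at most logarithmic singularities on
$Z$. By Proposition~\ref{subD} and Lemma~\ref{PL}, $u\leq0$. So $u$ attains its
maximum at the points of $\R\setminus Z$, and it is constant near them. The
second part of Proposition~\ref{subD} applies.
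\end{proof}

For polynomials $m(r,D)=O(\log r)$, so the Shapiro conjecture has been proved at
this point.

\subsection{Split Wronskians}

Let $\tau_k(z)$ be the determinant with rows
$$\f(z),\ldots,\f^{(k-1)}(z),\ \f(\bar z),\ldots,\f^{(p-k-1)}(\bar z),$$
and let $\tau_k^0$ be the same determinant for the vector
$(z^{j-1}/(j-1)!)_{j=1}^p$. Then $\tau_k^0=c_k(z-\bar z)^{k(p-k)}$ with
$c_k\neq0$, and $W_k=\tau_k/\tau_k^0$. If $\f$ is multiplied by a holomorphic
function $h$, then $\tau_k$ and $W_k$ are multiplied by
$h(z)^kh(\bar z)^{p-k}$.

The next argument is modelled on Ahlfors's extension of the Schwarz lemma
\cite{Ahl}. Similar maximum principles for Toda systems are used in \cite{DL,LM}.

\begin{proposition}\label{subA}
If $(\ref{stand})$ and $(\ref{asym})$ hold, then $A\equiv1$.
\end{proposition}

\begin{proof}
The three-term Pl\"ucker relation gives the Toda equations
$$\tau_k\,\partial\bar\partial\tau_k-\partial\tau_k\,\bar\partial\tau_k
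=\pm\tau_{k-1}\tau_{k+1},\qquad1\leq k\leq p-1,$$
with a sign depending only on $p$ and $k$. They hold for the $\tau_k^0$ as well,
and $\partial\bar\partial\log\tau_k^0=-k(p-k)/(4y^2)$. So where $y\neq0$ and
$W_k\neq0$,
$$\Delta\log|W_k/W|=\frac{k(p-k)}{y^2}
\left(1-\Re\frac{W_{k-1}W_{k+1}}{W_k^2}\right).$$
This is non-negative at any point where $k$ realizes the maximum in the
definition of $A$. For $k=0$ and $k=p$ we have $\log|W_k/W|\equiv0$. Thus at
every non-real point the continuous function $\log A$ is touched from below by a
smooth function whose Laplacian at that point is non-negative. It follows that
$\log A+\epsilon|z|^2$ minus a harmonic function has no local maximum when
$\epsilon>0$. So $\log A$ is subharmonic in $\C\setminus\R$. It vanishes on
$\R\setminus Z$ and has at most logarithmic singularities on $Z$. By
Lemma~\ref{PL}, $\log A\leq0$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{main}}

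Put $d(z)=\min\{1,\dist(z,Z)\}$. Let $L$ be the monic differential operator of
order $p$ which annihilates the functions $f_jW^{-1/p}$. Its coefficients are
holomorphic in $\C\setminus Z$, and $L$ does not change when $\f$ is multiplied
by a scalar function. In this subsection $C$ denotes constants depending only on
$p$.

\begin{lemma}\label{coef}
For large $r$ and $|z|\leq r$, the coefficients of $L$ are bounded by
$(S/d(z))^C$, where $r\leq S=S(r)=O(T(8r)+r)$. If the $f_j$ are polynomials of
degree at most $n$, the same bound holds for all $z$ with $S=Cn$.
\end{lemma}

\begin{proof}
Let $Y_0=1$ and $Y_k=W(f_1,\ldots,f_k)W^{-k/p}$. By the Frobenius factorization,
$L$ is the product of the operators $\partial-Y_k'/Y_k+Y_{k-1}'/Y_{k-1}$. So its
coefficients are fixed polynomials in the $Y_k'/Y_k$ and their derivatives.

The meromorphic function $Y_k^p$ is a rational expression in the ratios $f_j/f_1$
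and their derivatives. Hence its Nevanlinna characteristic at $4r$, and the number
of its zeros and poles in the disc of radius $2r$, are $O(T(8r)+\log r)$. In the
polynomial case it is a rational function of degree at most $Cn$. Choose a circle
centred at $z$, of radius between $d(z)/4$ and $d(z)/2$, whose distance from all
these zeros and poles is at least $d(z)/(CS)$. On this circle the differentiated
Poisson--Jensen formula, or the partial fraction expansion in the polynomial case,
bounds $Y_k'/Y_k$ and its first $p-1$ derivatives by $(S/d(z))^C$. The
coefficients of $L$ are holomorphic inside the circle, and the maximum principle
completes the proof.
\end{proof}

\begin{lemma}\label{Kbound}
Suppose that $(\ref{stand})$ holds and $A\equiv1$. Then
$|D(z)|\leq(S(2r)/d(z))^C$ for large $r$ and $|z|\leq r$. If the $f_j$ are of
finite order, then also $\|K(z)\|\leq(r/d(z))^{c}$, where $c$ depends on $\f$.
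\end{lemma}

\begin{proof}
Fix $z_0\notin Z$ with $|z_0|\leq r$. By Lemma~\ref{coef} there is
$s=(2S(2r)/d(z_0))^C$ such that the coefficients of $L$ are at most $s$ in the
discs of radius $1/s$ about $z_0$ and $\bar z_0$. Choose a branch of $W^{1/p}$ in
the first disc and the conjugate branch in the second. Let $\hat F$ be the Wronski
matrix of $\f W^{-1/p}$, and $\hat K=\hat F(z_0)\hat F(\bar z_0)^{-1}$. Write
$\hat F(z_0)=GF(z_0)$. Since $W$ is real, $\hat K=GK(z_0)\overline G^{-1}$, and
so $D(z_0)=\det(I+\hat K\overline{\hat K})$.

As $\det\hat F=1$, Cramer's rule shows that in the first disc
\begin{equation}\label{cramer}
\bigl|e_1^T\hat F(z)\hat F(\bar z)^{-1}e_p\bigr|=|\tau_1(z)/W(z)|
\leq|\tau_1^0(z)|\leq Cr^{p-1}.
\end{equation}
Put $z=z_0+t/s$ and $\Sigma=\operatorname{diag}(1,s,\ldots,s^{p-1})$. The left side
of (\ref{cramer}) equals $s^{1-p}|\alpha(t)X\beta(\bar t)|$, where
$X=\Sigma^{-1}\hat K\Sigma$ and
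$$\alpha(t)=e_1^T\hat F(z_0+t/s)\hat F(z_0)^{-1}\Sigma,\qquad
\beta(t)=\Sigma^{-1}\hat F(\bar z_0)\hat F(\bar z_0+t/s)^{-1}\Sigma e_p.$$
In the variable $t$, the equation $Lw=0$ in either disc becomes a monic equation
with coefficients bounded by $1$ in $|t|<1$. Such equations form a compact
family. If $\Phi_1,\Phi_2$ are the Wronski matrices of our two equations,
normalized by $\Phi_i(0)=I$, then $\alpha=e_1^T\Phi_1$ and $\beta=\Phi_2^{-1}e_p$.
For any two members of the family, the components of $\alpha$ are linearly
independent, and by (\ref{span}) so are those of $\beta$. Hence the $p^2$
functions $\alpha_i(t)\beta_j(\bar t)$ are linearly independent. By compactness,
$$\|X\|\leq C\max_{|t|\leq1/2}|\alpha(t)X\beta(\bar t)|.$$
Together with (\ref{cramer}) this gives $\|\hat K\|\leq(S(2r)/d(z_0))^C$, and the
bound for $D$ follows.

For finite order, $S(2r)$ is bounded by a power of $r$. The entries of $W^{1/p}G$
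and of its inverse are polynomials in $W'/W$ and its derivatives at $z_0$, so they
are bounded by a power of $r/d(z_0)$. This gives the bound for $K$.
\end{proof}

Under the hypotheses of Theorem~\ref{main} we have $A\equiv1$ by
Proposition~\ref{subA}. Since $d(z)\geq\min\{1,|y|\}$, Lemma~\ref{Kbound} gives
$m(r,D)=O(\log(T(16r)+r))$. By (\ref{growth}), the condition of
Theorem~\ref{crit} is satisfied. This proves Theorem~\ref{main}.

\subsection{Polynomials whose Wronskians have almost real zeros}

We turn to Theorem~\ref{LPthm}. Conditions (b) and (c) are equivalent by
Proposition~\ref{subA}. The same proposition shows that a polynomial vector whose
Wronskian has only real zeros satisfies
$$|W_k(z)|\leq|W(z)|^{k/p}|W(\bar z)|^{1-k/p}.$$
This inequality survives multiplication by holomorphic functions and passage to
the limit. Together with Hurwitz's theorem, this shows that (a) implies (c).

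From now on we assume (c), and constants may depend on $\f$. By
Theorem~\ref{main} we may suppose that $\f$ is real, and after a real translation
that $W(0)\neq0$.

\begin{proposition}\label{almost}
For a sequence of values $R\to\infty$ there are real polynomial vectors $\P$ of
degree at most $n=R^{O(1)}$, and real functions $h$, holomorphic and zero-free in
the disc of radius $R/2$, such that $\P/h=\f+O(R^{-2})$ on every compact set, and
\begin{equation}\label{factor}
W(\P)(\zeta)=W(0)\prod_j\bigl(1-(\alpha_j+i\beta_j)\zeta\bigr),\qquad
\sum_j|\beta_j|=O\Bigl(\frac{\log R}R\Bigr),
\end{equation}
with real $\alpha_j,\beta_j$.
\end{proposition}

\begin{proof}
Take $\rho\geq1$ with $\log^+\|\f(z)\|=O(|z|^\rho)$. Then $W$ has $O(r^\rho)$
zeros in $|z|\leq r$. So there are arbitrarily large $R$ for which the circle
$|z|=R$ has distance at least $\sigma=R^{-\rho-1}$ from $Z$. By Hadamard's
factorization,
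\begin{equation}\label{low}
|W(z)|\geq\exp(-R^{\rho+2})\quad\mbox{if}\quad|z|\leq R
\ \mbox{and}\ \dist(z,Z)\geq e^{-R}.
\end{equation}
Let $n=\lceil R^{2\rho+6}\rceil$, and let $\g$ be the Taylor polynomial of $\f$ of
degree $n$. Then $\|\g-\f\|\leq2^{-n}\exp(O(R^\rho))$ for $|z|\leq2R$. Define
$$\E(z)=\g(z)+(z/R)^{2n}\g(R^2/z).$$

We locate the zeros of $W(\E)$ in $|z|<R$. The maximum principle, applied to the
polynomial $(z/R)^n\g(R^2/z)$, bounds the second term of $\E$ by
$|z/R|^n\exp(O(R^\rho))$ in this disc. With Cauchy's estimates we obtain that
$\E-\f$ and $W(\E)-W$ are $O(\exp(-R^{\rho+3}))$ for $|z|\leq R-\sigma/2$. Apply
(\ref{low}) and Rouch\'e's theorem to the components of the union of the discs of
radius $e^{-R}$ about the zeros of $W$. We find that the zeros of $W(\E)$ in
$|z|\leq R-\sigma/2$ correspond bijectively, with multiplicities, to the zeros of
$W$ in $|z|<R$, and that corresponding zeros are at distance $O(R^\rho e^{-R})$.
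Call the remaining zeros of $W(\E)$ in $|z|<R$ {\em new}.

On the circle $|z|=R$ we have $R^2/z=\bar z$. There the Wronski matrix of $\E$ is
$F_\g(z)+BF_\g(\bar z)$, where $F_\g$ is the Wronski matrix of $\g$ and
$\|B\|=O(n^{p-1})$. By (\ref{low}) and the bound for $\g-\f$, it has the form
$(I+BK(\bar z)+o(1))F(z)$. Lemma~\ref{Kbound} now gives $|W(\E)/W|\leq R^{O(1)}$
on the circle. Since $W(\E)(0)=W(0)$, Jensen's formula yields
\begin{equation}\label{jensen}
\sum_{b\ \mathrm{new}}\log\frac R{|b|}=O(\log R).
\end{equation}

The function $\zeta=z/(1+z^2/R^2)$ maps $|z|<R$ conformally onto the complement of
the two real rays $|\zeta|\geq R/2$. The Laurent polynomial $z^{-n}\E(z)$ is
invariant under $z\mapsto R^2/z$, so it is a polynomial of degree at most $n$ in
$1/\zeta=1/z+z/R^2$. Hence
$$\P(\zeta)=h(\zeta)\E(z),\qquad h(\zeta)=(\zeta/z)^n,$$
is a real polynomial vector of degree at most $n$, with $W(\P)(0)=W(0)$. On
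compact sets $z=\zeta+O(R^{-2})$, so $\P/h=\f+O(R^{-2})$.

The non-real zeros of $W(\P)$ are the points $\zeta(b)$, where $b$ is a non-real
zero of $W(\E)$ in $|z|<R$. We have
$$|\Im(1/\zeta(b))|=|\Im b|\,(|b|^{-2}-R^{-2}).$$
For a new zero, $|b|>R/2$ and this is at most $(4/R)\log(R/|b|)$. The other zeros
contribute $O(R^{2\rho}e^{-R})$ in total. So (\ref{factor}) follows from
(\ref{jensen}).
\end{proof}

\subsection{Moving the zeros to the real line}

We denote the variable by $z$ again. Fix a closed annulus $\Gamma$, centred at $0$
and disjoint from $Z$. Constants may now depend on $\Gamma$ too. Let $\kappa$ be
the determinant $\tau_1$ of $\f$.

\begin{proposition}\label{move}
For large $R$ there is a polynomial vector $\widetilde\P$ of degree at most $n$,
whose Wronskian has only real zeros, such that $\f_R=\widetilde\P/h$ has the
following properties. First, $W(\f_R)\to W$ uniformly on $\Gamma$. Second, the
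determinant $\tau_1$ of $\f_R$, which we denote by $\kappa_R$, satisfies
$\|\kappa_R-\kappa\|_{L^2(\Gamma)}=O(R^{-1/4})$.
\end{proposition}

\begin{proof}
For $t\in\C$ put
$$w_t(z)=W(0)\prod_j\bigl(1-(\alpha_j+t\beta_j)z\bigr).$$
Then $w_i=W(\P)$, and for real $t$ the polynomial $w_t$ has only real zeros.

Let $\mathcal C$ be the cone of all exterior products $\omega$ of $p$ polynomials
of degree at most $n$. It is an irreducible variety of dimension $N+1$, where
$N=p(n+1-p)$. The Wronskian $W(\omega)$ and the determinant $\tau_1(\omega;z)$ are
linear in $\omega$. The polynomial $W(\omega)$ has degree at most $N$, and it is
non-zero on $\mathcal C\setminus\{0\}$. So $\|\omega\|=O(\|W(\omega)\|)$ for fixed
$n$, and $W$ is a finite map of $\mathcal C$ to $\C^{N+1}$. Consequently
$$\mathcal X=\{(t,\omega)\in\C\times\mathcal C:\ W(\omega)=w_t\}$$
is an algebraic curve, each component of which is a finite branched covering of
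the $t$-plane. Let $(t,\omega)\in\mathcal X$ with $t$ real. By Theorem~\ref{main},
$\omega$ is a multiple of a real element, and as $w_t$ is real, $\omega$ itself is
real. By Proposition~\ref{subA},
\begin{equation}\label{realt}
|\tau_1(\omega;z)|\leq|\tau_1^0(z)w_t(z)|.
\end{equation}

We extend this bound to $\Im t\geq0$. Fix a non-real $z$. Then $w_t(z)$ is a
polynomial in $t$ without real zeros, and its degree $\nu$ is the number of
non-zero $\beta_j$. Replace each of its factors $a+bt$ that vanishes in the upper
half-plane by $\bar a+\bar bt$, and call the result $\tilde w(t)$. Since
$\|\omega\|=O(|t|^\nu)$ as $t\to\infty$, the function
$\tau_1(\omega;z)/\tilde w(t)$ is holomorphic and bounded on the part of
$\mathcal X$ over $\Im t\geq0$. By (\ref{realt}) and the maximum principle, its
modulus is at most $|\tau_1^0(z)|$. Hence
\begin{equation}\label{upper}
|\tau_1(\omega;z)|\leq|\tau_1^0(z)W(0)|
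\prod_j\bigl(|1-\alpha_jz|+|t\beta_jz|\bigr),\qquad\Im t\geq0.
\end{equation}

Let $\mathcal X^+$ be the part of $\mathcal X$ over the half-disc
$|t|\leq\sqrt R$, $\Im t\geq0$. As $w_i/h^p\to W$ locally uniformly, the zeros of
$w_i$ stay away from $\Gamma$, so the factors in (\ref{factor}) are bounded away
from zero on $\Gamma$. Also $\sqrt R\sum|\beta_j|\to0$. Therefore $w_t/w_i\to1$
uniformly for $z\in\Gamma$ and $|t|\leq\sqrt R$, and the right side of
(\ref{upper}) is $O(|w_i(z)|)$. It follows that
$$\kappa_\omega(z)=\frac{\tau_1(\omega;z)}{h(z)h(\bar z)^{p-1}}$$
is bounded for $z\in\Gamma$ and $(t,\omega)\in\mathcal X^+$, uniformly in $R$.

Now consider
$$\Psi(t,\omega)=\Re\iint_\Gamma\bigl(\kappa_\omega(z)-\kappa(z)\bigr)
\bigl(\kappa_\omega(\bar z)-\kappa(\bar z)\bigr)\,dx\,dy.$$
This is the real part of a polynomial in $\omega$, so it is harmonic on
$\mathcal X$. On $\mathcal X^+$ we have $|\Psi|\leq C_0$, with $C_0$ independent of
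$R$. At the point over $t=i$ given by $\P$ we have $\Psi=O(R^{-4})$. For real $t$,
the element $\omega$ is real, and $\Psi=\|\kappa_\omega-\kappa\|^2_{L^2(\Gamma)}$.
Let $\mu$ be the minimum of $\Psi$ over the points of $\mathcal X^+$ with real $t$,
and let $\varpi(t)$ be the harmonic measure of the semicircle in the half-disc. By
the minimum principle, $\Psi\geq\mu-2C_0\varpi(t)$ on $\mathcal X^+$. Since
$\varpi(i)=O(R^{-1/2})$, we get $\mu=O(R^{-1/2})$. Take for $\widetilde\P$ a vector
representing a point where $\mu$ is attained.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{LPthm}}

Let $L_R$ and $L_\infty$ be the monic operators of order $p$ which annihilate the
components of $\f_R$ and $\f$. Write
$L_R-L_\infty=\sum_{j=0}^{p-1}\delta_j\partial^j$ and $\delta=(\delta_j)$. The
operator $L_R$ is obtained from the operator $L$ of $\widetilde\P$ by conjugation
with $W(\f_R)^{1/p}$, and $W(\f_R)\to W$ on $\Gamma$. So by Lemma~\ref{coef},
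$\|\delta\|\leq R^{O(1)}$ on compact subsets of the interior of $\Gamma$. We claim
that $\delta\to0$ on such subsets.

Suppose not. Then there is a closed disc $|z-z_0|\leq2s_0$ in the interior of
$\Gamma$ such that $J(s)=\max_{|z-z_0|\leq s}\|\delta(z)\|$ satisfies
$J(s_0)\geq\epsilon_0>0$ for infinitely many $R$. Divide $[s_0,2s_0]$ into
intervals of length $\lambda\asymp1/\log R$. If their number is a large enough
multiple of $\log R$, then $J$ cannot double on each of them, because
$J(2s_0)\leq R^{O(1)}$. So there is a point $z_1$ with
$$J_1:=\|\delta(z_1)\|\geq\epsilon_0,\qquad
\|\delta(z)\|\leq2J_1\quad\mbox{for}\quad|z-z_1|\leq\lambda.$$
In the disc $|z-z_1|\leq\lambda/2$ we then have
$\|\delta^{(i)}\|=O(J_1\lambda^{-i})$.

By Cramer's rule, $\kappa(z)=\pm\f(z)\,(WF^{-1}e_p)(\bar z)$, and similarly for
$\kappa_R$. Thus $L_\infty\kappa=0$ and $L_R\kappa_R=0$, and for $0\leq l<p$,
\begin{equation}\label{el}
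v_l:=\sum_j\delta_j\,\partial^j\bar\partial^l\kappa
=\bar\partial^lL_R(\kappa-\kappa_R).
\end{equation}
By (\ref{span}), the matrix $(\partial^j\bar\partial^l\kappa)_{0\leq j,l<p}$ is
invertible on $\Gamma$. So $|v_l(z_1)|\geq cJ_1$ for some $l$, with $c>0$
independent of $R$. The gradient of $v_l$ is $O(J_1/\lambda)$ in
$|z-z_1|\leq\lambda/2$. Let $\chi$ be a standard mollifier centred at $z_1$, whose
width is a sufficiently small fixed multiple of $\lambda$. Then
$|\iint\chi v_l|\geq cJ_1/2$. On the other hand, integrating by parts in the right
side of (\ref{el}), we obtain
$$\Bigl|\iint\chi v_l\Bigr|
=O\bigl((1+J_1)\lambda^{-2p}\|\kappa-\kappa_R\|_{L^2(\Gamma)}\bigr)
=O\bigl((1+J_1)(\log R)^{2p}R^{-1/4}\bigr).$$
This contradicts $J_1\geq\epsilon_0$, and the claim is proved.

Take a circle centred at $0$ in the interior of $\Gamma$. Multiply $\widetilde\P$ by
a constant invertible matrix, so that the Wronski matrices of $\f_R$ and $\f$ agree
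at one point of this circle. Solutions of a linear equation depend continuously on
the coefficients, so $\f_R\to\f$ uniformly on the circle. By the maximum principle
the same holds inside it. Since $\Gamma$ can be taken arbitrarily far from the
origin, $\f$ is approximable. This proves Theorem~\ref{LPthm}.

\section{Applications and examples}

\subsection{Conditions in terms of growth}

Let $N(r)$ be the Nevanlinna counting function of the zeros of $W$, and put
$$T_j(r)=\frac1{2\pi}\int_0^{2\pi}
\log\max\bigl\{|f_j(re^{i\theta})|,|f_j(re^{-i\theta})|\bigr\}\,d\theta.$$
Each of the two conditions below says that $W$ has as many zeros as the size of
$\f$ permits, up to $o(r)$.

\begin{corollary}\label{count}
Let the $f_j$ be of finite order and satisfy $(\ref{stand})$. Suppose that for a
sequence of values $r\to\infty$, either
$$\mathrm{(i)}\ \ N(r)\geq pT(r)-o(r),\qquad\mbox{or}\qquad
\mathrm{(ii)}\ \ N(r)\geq\sum_jT_j(r)-o(r).$$
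Then $\f$ is equivalent to a real vector, and it is approximable.
\end{corollary}

\begin{proof}
Let $\Lambda(z)$ be the maximum of $2$, of $1/|y|$, and of the $|f_j^{(i)}/f_j|$,
$i<p$, at $z$ and $\bar z$. By the lemma on the logarithmic derivative,
$m(r,\Lambda)=O(\log r)$. Expanding the determinants $\tau_k$, we obtain
$$|W_k|\leq\Lambda^C\|\f(z)\|^k\|\f(\bar z)\|^{p-k},\qquad
|W_k|\leq\Lambda^C\prod_j\max\{|f_j(z)|,|f_j(\bar z)|\}.$$
The first inequality shows that $B=\Lambda^C\|\f\|^p/|W|$ is at least $1$, and that
$A(z)\leq B(z)B(\bar z)$. By Jensen's formula,
$m(r,A)\leq2(pT(r)-N(r))+O(\log r)$. The second inequality gives
$m(r,A)\leq\sum_jT_j(r)-N(r)+O(\log r)$. So (\ref{asym}) holds in both cases.
\end{proof}

Condition (i) is automatic if $T(r)=o(r)$. Condition (ii) holds in the following
two cases.

1. The functions are $f_j=u_je^{h_j}$, where the $h_j$ are real polynomials of any
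degrees and the $u_j$ are complex entire functions of exponential type zero. Indeed,
$T_j(r)\leq o(r)$, because $\Re h_j$ is symmetric and has constant mean over
circles. For linear $h_j$ and polynomial $u_j$, the reality statement is the
theorem of \cite{MTV2} mentioned in the introduction.

2. Each $f_j$ is the Fourier transform of a complex measure on
$[-\sigma_j,\sigma_j]$, and $W$ has $(2r/\pi)\sum\sigma_j+o(r)$ zeros on $[-r,r]$.
Indeed, $T_j(r)\leq2\sigma_jr/\pi+O(1)$.

For $p=2$ the approximable functions have a geometric description. Let $g$ be a real
meromorphic function with only real critical points. The inequality $|Q|\leq1$ means
that $|g'|/|\Im g|\geq1/|y|$. It holds if and only if $g$ has no non-real asymptotic
values. If there are none, then each component of $g^{-1}(\C\setminus\R)$ lies in a
half-plane and is mapped conformally onto a half-plane, and the Schwarz--Pick lemma
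gives the inequality. Conversely, the inequality shows that lifts of rectifiable
paths in $\C\setminus\R$ have finite hyperbolic length, so $g$ is a covering over
each half-plane. Thus {\em a meromorphic function of finite order is a limit of
rational functions with real critical points if and only if, up to a fractional
linear transformation, it is real and all its critical points and finite asymptotic
values are real}.

\subsection{Second order equations and sharpness}

In both examples, $\f$ is a basis of solutions of an equation $w''+qw=0$ with entire
$q$, normalized by $W=1$. Such a vector satisfies (\ref{stand}). If $q$ is not real,
then $\f$ is not equivalent to a real vector. It is not approximable either, since
the operators $L$ of the approximating vectors would have real coefficients.

First let $q=-\lambda^2$, where $\lambda=\epsilon(1+i)$ and $\epsilon>0$. Then
$W_1=\sin(2\lambda y)/(2\lambda y)$, and $m(r,A)\sim4\epsilon r/\pi$. So the zero in
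(\ref{asym}) cannot be replaced by a positive number, even for functions of
exponential type.

The second example shows that (\ref{growth}) cannot be relaxed.

\begin{proposition}
There is a real $\lambda$ such that a basis $\f$ of solutions of
\begin{equation}\label{ex}
w''+(\cos^2z+i\sin z-\lambda)w=0
\end{equation}
with $W=1$ satisfies $A\equiv1$ and $\log T(r)=O(r)$.
\end{proposition}

\begin{proof}
The bound for $T$ follows from Gronwall's inequality. For $\psi(y)=w(iy)$ the
equation reads
$$-\psi''+(\cosh^2y-\sinh y)\psi=\lambda\psi.$$
The potential is real and tends to $+\infty$, so there is a real eigenvalue
$\lambda$. Let $w_0$ be the solution of (\ref{ex}) given by its eigenfunction.

Put $t=e^{\mp iz}$ for $\pm y>0$. Then (\ref{ex}) becomes
$$(t\,d/dt)^2w=\bigl(t^2/4\mp t/2+O(1)\bigr)w,$$
which has an irregular singular point of rank one at $t=\infty$. Its solution that
decays along the positive ray has the standard asymptotics in $|\arg t|\leq\pi$
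\cite[Ch.~7, \S2]{Olver}. Thus, uniformly for $|x|\leq\pi$,
$$w_0\sim c_+e^{-t/2}\quad(y\to+\infty),\qquad
w_0\sim c_-t^{-1}e^{-t/2}\quad(y\to-\infty),$$
with $c_\pm\neq0$. In particular $|w_0(z)|\leq C\exp(-\frac12e^{|y|}\cos x)$ for
$|x|\leq\pi$.

The function $w_1(z)=w_0(\pi-z)$ also solves (\ref{ex}). It is independent of $w_0$,
because it decays on the line $x=\pi$, where $w_0$ grows. For $0\leq x\leq\pi$ we have
$|w_1(z)|\leq C\exp(\frac12e^{|y|}\cos x)$. So $\tau_1$, which is a constant multiple
of $w_0(z)w_1(\bar z)-w_1(z)w_0(\bar z)$, is bounded in this strip. Using
$w_0(-\pi-z)$ in place of $w_1$, we see that it is bounded for $-\pi\leq x\leq0$ as
well. Translation by $2\pi$ acts on the solutions with determinant $1$, so $\tau_1$ is
periodic, and hence bounded in the plane. Therefore $A\leq\max\{1,C/|y|\}$, and
$A\equiv1$ by Proposition~\ref{subA}.
\end{proof}

The coefficient of (\ref{ex}) is not real. So both Theorem~\ref{main} and
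Theorem~\ref{LPthm} fail for functions with $\log T(r)=O(r)$.

\end{document}
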